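\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\let\eps\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{A Strongly Polynomial Algorithm for Quadratic Costs\\ on Flows and on All Combinatorial Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a separable convex quadratic function can be minimized exactly over any combinatorial polyhedron in strongly polynomial time. The number of operations depends on the dimension and on the encoding length of the constraint normals, but not on the linear costs, the quadratic costs, or the right-hand sides. This extends the theorems of Tardos and of Frank and Tardos from linear to quadratic objectives. Such a result was known for single-commodity flows and a few other special cases. The proof has three ingredients:
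(1) Diophantine approximation turns a good approximate solution into a direction in which all constraints may be released.
(2) One linear system and two linear programs locate the scale at which such a direction becomes visible.
(3) One more linear program, with a small constraint matrix, gains exponential precision at that scale.
We obtain strongly polynomial algorithms for quadratic multicommodity flows, for traffic equilibria with affine latencies, and for weighted projections onto matching and matroid intersection polytopes. For min-cost flow with quadratic costs, the bound drops from $O(m^4\log m)$ to $O(m^2\log m\,(m+n\log n))$.
\end{abstract}

\section{Introduction}

The min-cost flow problem has linear costs and sign constraints. The electrical flow problem has quadratic costs and no sign constraints. Becker and Karrenbauer~\cite{BK} solve the first by a sequence of instances of the second, using only field operations and comparisons. They stop when the duality gap is below~$1$, and then use the integrality of the data to snap to the optimum. Their bound of $\tilde O(m^{3/2})$ has since been improved to almost-linear time~\cite{CKL,BCK}; see~\cite{HJS} for recent progress on combinatorial methods. In all of these algorithms, the number of operations grows with the length of the input numbers.

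For linear objectives, this dependence can be removed. Tardos~\cite{Tardos} solves linear programs in time that depends on the constraint matrix alone. Frank and Tardos~\cite{FT} optimize in strongly polynomial time over every $0/1$ polytope that admits a polynomial-time algorithm at all.

We ask whether the same holds for the common generalization of the two flow problems, namely separable convex quadratic costs together with inequalities. This is the natural frontier. Hochbaum~\cite{H94} showed that general separable convex objectives admit no strongly polynomial algorithm in the standard algebraic models, and she raised the quadratic case as an open problem (see also~\cite{H07}). Separability cannot simply be dropped either. Minimizing $\|Bx-b\|_2^2$ over $x\ge0$ for an arbitrary matrix $B$ decides feasibility of arbitrary linear programs, which is Smale's ninth problem.

V\'egh~\cite{Vegh} settled the question for single-commodity flows. To our knowledge, it has remained open for totally unimodular matrices, for multicommodity flows, and for general polytopes given by an oracle. We answer it for all of them. The difficulty is that the optimal active set depends on the quadratic coefficients through determinants of high degree, so the rounding technique of Frank and Tardos does not apply to these coefficients. Instead, we arrange that they never enter the constraint matrix of a linear program.

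\subsection{Other Related Work}

Convex quadratic programming is solvable in weakly polynomial time~\cite{KTK}. Hochbaum and Shanthikumar~\cite{HS} reduce separable convex minimization to linear programming. Their bound is polynomial in the largest subdeterminant, rather than in its logarithm, and it depends on the right-hand side and on the accuracy. Granot and Skorin-Kapov~\cite{GS} extend Tardos' method to strictly convex quadratic programs, but their number of operations depends on the encoding length of the Hessian. Strongly polynomial algorithms for special cases include those for polymatroid bases~\cite{Fuji}, series-parallel networks~\cite{Tamir}, and transportation problems with a fixed number of sources~\cite{CH}.

The closest work is V\'egh's $O(m^4\log m)$ algorithm for quadratic min-cost flows~\cite{Vegh}. We take over its overall plan, which descends from Tardos' variable fixing: solve an equality-constrained trial problem, measure its error, and refine at that scale until a constraint is decided. That algorithm decides one arc at a time and refines by augmenting paths. Neither step is available with exponentially many constraints or exponentially large subdeterminants.

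Our proximity argument follows Cook et al.~\cite{CGST} and~\cite{HS}. The use of Diophantine approximation follows~\cite{FT}. The compact description of a parabola is the sawtooth construction of Yarotsky~\cite{Yar}, in the linear form used by Beach et al.~\cite{BHH}. The idea of such lifted approximations goes back to Ben-Tal and Nemirovski~\cite{BN}.

\subsection{Our contribution}

An \emph{operation} is an addition, subtraction, multiplication, division or comparison of rationals. Throughout,
\[
f(x)=\sum_{i=1}^n\Big(c_ix_i+\tfrac12q_ix_i^2\Big),\qquad c\in\QQ^n,\quad q\in\QQ_{\ge0}^n .
\]
Let $\eta\ge2$ be an integer, let $\HH\subseteq\ZZ^N$ be a set of vectors with $\|h\|_1\le\eta$, and let
\[
K=\{z\in\RR^N: h^Tz\ge0\text{ for all }h\in\HH\}.
\]
A \emph{separation oracle} for $K$ takes a rational $z$, and either confirms $z\in K$ or returns an $h\in\HH$ with $h^Tz<0$.

\begin{theorem}\label{main}
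There is a deterministic algorithm that, given $c$, $q$, a vector $b\in\QQ^{N-n}$, the bound $\eta$ and a separation oracle for $K$, solves
\[
\min\{f(x):(x,b)\in K\}
\]
exactly, or reports infeasibility or unboundedness, with $\poly(N,\log\eta)$ operations and oracle calls. The oracle is called only on points of encoding length $\poly(N,\log\eta)$, and all intermediate numbers have length polynomial in the input length.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item For an integer matrix $A$, the problem $\min\{f(x):Ax\le b\}$ can be solved with a number of operations polynomial in the encoding length of $A$ alone.
\item If linear functions can be optimized in polynomial time over a family of $0/1$ polytopes, then $f$ can be minimized over it in strongly polynomial time.
\item Multicommodity flows with convex quadratic arc costs, and Wardrop equilibria with nondecreasing affine latencies, can be computed in strongly polynomial time.
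\item In 1.\ and 2., the Hessian may be any symmetric diagonally dominant matrix with nonnegative diagonal.
\end{enumerate}
\end{corollary}

For networks, the same method improves V\'egh's bound by almost a factor of $m$.

\begin{theorem}\label{network}
The min-cost flow problem with separable convex quadratic costs on a connected graph with $n$ nodes and $m$ arcs can be solved exactly with $O(m^2\log m\,(m+n\log n))$ operations.
\end{theorem}

The proof of Theorem~\ref{main} has the following parts.
\begin{enumerate}
\item We relax the cone $K$ by a growing subspace. An accurate solution that is far from this subspace yields a new direction that can be added to it (Section~\ref{sec:snap}). Hence there are at most $N$ such steps, however many constraints there are.
\item We compute a number $r$ such that some optimum lies within $2^{\poly}\,r$ of a trial point, while every optimum lies at distance at least $2^{-\poly}\,r$ from the subspace (Lemma~\ref{scale}).
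\item We bridge the exponential gap between these bounds with one linear program (Lemma~\ref{refine}).
\end{enumerate}
Two limits should be stated. We obtain no improvement for purely linear costs. Moreover, the dependence on the constraint normals remains, so flows with arbitrary gain factors are not covered.

\subsection{The Problem and its Relaxations}

For a linear subspace $L\subseteq\RR^N$, we consider the relaxation
\[
P(L):\qquad \min\{f(x):(x,b)\in K+L\}.
\]
The input problem is $P(\{0\})$. Until Section~\ref{sec:init}, we assume that it has an optimal solution. We write $\HH_L=\{h\in\HH:h\perp L\}$ and $\dist(z,L)=\min_{\ell\in L}\|z-\ell\|_\infty$, and we fix the integers
\[
M=2^{N^2}(4\eta)^N,\qquad \theta=N\cdot N!\cdot M^N,\qquad \Gamma=N\cdot N!\cdot\theta^N .
\]
Their logarithms are $\poly(N,\log\eta)$.

\begin{definition}
A subspace $L$ is \emph{safe} if
\begin{enumerate}
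\item it is given by a basis of integer vectors with entries of absolute value at most $M$,
\item $K+L=\{z:h^Tz\ge0\text{ for all }h\in\HH_L\}$, and
\item $P(L)$ has the same optimal value as the input problem.
\end{enumerate}
\end{definition}

The subspace $\{0\}$ is safe. By Cramer's rule, a safe subspace has the form $\{z:Ez=0\}$ for an integer matrix $E$ whose rows have $\ell_1$-norm at most $\theta$.

Let $Q=\{i:q_i>0\}$. Any two minimizers of $f$ over a convex set agree on $Q$, since otherwise their midpoint would be better. If $L$ is safe, then an optimum of the input problem is also optimal for $P(L)$. So \emph{every optimum of $P(L)$ has the correct coordinates on $Q$}. Once these are known, the remaining problem is linear.

\section{Snapping to the Optimal Face}\label{sec:snap}

An approximate solution cannot be rounded to the optimum here, because we do not want to pay for the length of its denominators. We round only its direction modulo $L$, and obtain a short integer vector along which the constraints can be released.

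We use simultaneous Diophantine approximation~\cite{LLL}, \cite[Section~5.3]{GLS}. Given $\bar w\in\QQ^N$ and a rational $0<\alpha<1$, one can find in polynomial time an integer $1\le p\le2^{N(N+1)/4}\alpha^{-N}$ and a vector $a\in\ZZ^N$ with $\|p\bar w-a\|_\infty\le\alpha$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A safe subspace $L$ and a point $z\in(K+L)\setminus L$.}
\KwOut{A subspace of dimension $\dim L+1$.}
Choose a set $J$ of $\dim L$ coordinates onto which $L$ projects bijectively.\;
Let $z'\in z+L$ be the point with $z'_J=0$, and let $w:=z'/\|z'\|_\infty$.\;
Round each entry of $w$ to a multiple of $1/(4\eta M)$ by binary search, and call the result $\bar w$.\;
Find an integer $1\le p\le M$ and $a\in\ZZ^N$ with $\|p\bar w-a\|_\infty\le1/(4\eta)$.\;
\Return $L+\RR a$.
\caption{Snap}\label{alg:snap}
\end{algorithm}

\begin{theorem}\label{snap}
Let $L$ be safe, and let $x$ be feasible for $P(L)$. Suppose that $\|x-x^*\|_\infty\le\eps$ for some optimum $x^*$ of $P(L)$, and that $z=(x,b)$ satisfies $\dist(z,L)>2M\eta\eps$. Then Algorithm~\ref{alg:snap} returns a safe subspace of dimension $\dim L+1$ with $\poly(N,\log\eta)$ operations.
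\end{theorem}

\begin{proof}
The vector $\bar w$ has encoding length $\poly(N,\log\eta)$, which gives the bound on the operations. We have
\[
\|pw-a\|_\infty\le\frac p{4\eta M}+\frac1{4\eta}\le\frac1{2\eta}.
\]
Since $a$ is integral, $w_J=0$ and $\|w\|_\infty=1$, it follows that $a_J=0$ and $\|a\|_\infty=p$. Thus $a\notin L$, and the entries of $a$ are bounded by $M$.

Let $h\in\HH_L$. Then $h^Tw=h^Tz/\|z'\|_\infty\ge0$ and $|p\,h^Tw-h^Ta|\le1/2$. The integer $h^Ta$ is therefore nonnegative, and so $a\in K+L$. Consequently
\[
K+L+\RR a=\{y:h^Ty\ge0\text{ for all }h\in\HH_L\text{ with }h^Ta=0\}.
\]
Indeed, the inclusion from left to right is clear, and any $y$ on the right satisfies $y+ta\in K+L$ for large $t$. This is the second condition for safety.

Now consider a constraint that is dropped, so that $h^Ta\ge1$. Then $h^Tw\ge1/(2p)$, and
\[
h^Tz\ge\frac{\|z'\|_\infty}{2p}\ge\frac{\dist(z,L)}{2M}>\eta\eps\ge|h^T(z-(x^*,b))| .
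\]
Hence $h^T(x^*,b)>0$. All dropped constraints are slack at $x^*$. By convexity, $x^*$ remains optimal without them, and the optimal value does not change.
\end{proof}

\section{The Relaxation Algorithm}

It remains to find the point $x$ that Theorem~\ref{snap} requires. We need two tools.

\subsection{Proximity}

The first tool says that the optimum moves little when the right-hand sides, or the centers of the parabolas, move little. The bound does not depend on $q$.

\begin{lemma}\label{prox}
Let $X=\{x:Gx\ge\beta\}$ and $X'=\{x:Gx\ge\beta'\}$, where $G$ is an integer matrix whose rows have $\ell_1$-norm at most $\theta$, and $\|\beta-\beta'\|_\infty\le\delta$. Suppose that $f$ attains its minimum over $X$. Suppose further that $x'$ minimizes a linear function $g^Tx$ over $X'$, where
\[
|g_i-\partial_if(x')|\le q_i\delta\qquad\text{for all }i.
\]
Then some minimizer $x$ of $f$ over $X$ satisfies $\|x-x'\|_\infty\le\Gamma\delta$.
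\end{lemma}

\begin{proof}
Let $x$ be a minimizer that is closest to $x'$ in the $\ell_1$-norm, and let $v=x-x'$. Consider the cone of all $w$ such that, for every row $a^T$ of $G$ and for every unit vector $a$, the number $a^Tw$ is zero or has the sign of $a^Tv$. This cone is pointed and contains $v$. By Cramer's rule and Carath\'eodory's theorem, $v=\sum_j\lambda_jw^j$ with at most $n$ terms, where $\lambda_j>0$ and the $w^j$ are nonzero integer vectors of the cone with $\|w^j\|_\infty\le N!\,\theta^N$. It suffices to show that $\lambda_j\le\delta$ for all $j$.

Suppose that some term $\lambda w$ has $\lambda>\delta$. Let $a^T$ be a row of $G$. If $a^Tw>0$, then $a^Tv\ge\lambda>\delta$, so this row is slack at $x$ in $X$. If $a^Tw<0$, then $a^Tv\le-\lambda<-\delta$, so it is slack at $x'$ in $X'$. Thus $x-tw\in X$ and $x'+tw\in X'$ for small $t>0$. By optimality,
\[
\nabla f(x)^Tw\le0\le g^Tw .
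\]
On the other hand, if $w_i\ne0$, then $v_i$ has the sign of $w_i$ and $|v_i|\ge\lambda$. Therefore
\[
(\nabla f(x)-g)^Tw=\sum_i\big(q_iv_i+\partial_if(x')-g_i\big)w_i\ge(\lambda-\delta)\sum_iq_i|w_i|\ge0 .
\]
It follows that $\nabla f(x)^Tw=0$ and that $q_iw_i=0$ for all $i$. So $x-tw$ is also a minimizer for small $t>0$, and it is closer to $x'$. This contradicts the choice of $x$.
\end{proof}

\subsection{Approximating a Parabola}

The constant $\Gamma$ is exponentially large, so we have to interpolate $f$ on an exponentially fine grid. The following known construction~\cite{Yar,BHH} does so with few variables and with constraint coefficients in $\{0,\pm1,\pm2\}$.

\begin{lemma}\label{saw}
For $t_0\in[0,1]$ and an integer $k\ge0$, let
\[
\psi_k(t_0)=\max\Big\{\sum_{j=1}^k4^{-j}t_j\;:\;0\le t_j\le2t_{j-1},\ \ t_j\le2-2t_{j-1}\ \text{ for }j=1,\dots,k\Big\}.
\]
Then $\psi_k$ is the piecewise linear interpolation of $t(1-t)$ at the multiples of $2^{-k}$.
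\end{lemma}

\begin{proof}
We use induction, starting from $\psi_0=0$. With $T(t)=\min\{2t,2-2t\}$, we have
\[
\psi_k(t)=\tfrac14\max\{s+\psi_{k-1}(s):0\le s\le T(t)\}.
\]
The function $s+\psi_{k-1}(s)$ interpolates $2s-s^2$, and is thus nondecreasing on $[0,1]$. So the maximum is attained at $s=T(t)$. The map $T$ sends each cell of the grid of width $2^{-k}$ affinely onto a cell of the grid of width $2^{-(k-1)}$. The claim now follows from the identity $\frac14\big(2T(t)-T(t)^2\big)=t(1-t)$.
\end{proof}

\subsection{The Method}

Let $L$ be the current subspace. We first find a feasible point that is as close to $L$ as possible, and call its distance $r_1$. We then minimize $f$ over the parallel translate of $L$ through this point. No inequality is involved in this step, so it is a linear system, and on a network it is an electrical flow problem. Its solution is the \emph{trial point} $\hat x$. A second number $r_2$ measures how far the gradient at $\hat x$ is from proving optimality. The sum $r=r_1+r_2$ is the scale at which we refine.

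Let $k$ be the least integer with $2^k>18N\Gamma^3\theta\eta^2M$. For a radius $R>0$, the refinement is the linear program
\begin{equation}\label{lp}
\begin{aligned}
\min\quad&\nabla f(\hat x)^Tx-R\sum_{i=1}^nq_i\sum_{j=1}^k4^{-j}t_{ij}\\
\text{s.t.}\quad&(x,b)\in K+L,\qquad t_{i0}=x_i-\hat x_i+R,\qquad 0\le t_{i0}\le2R,\\
&0\le t_{ij}\le2t_{i,j-1},\qquad t_{ij}\le4R-2t_{i,j-1}\qquad(1\le i\le n,\ 1\le j\le k).
\end{aligned}
\end{equation}

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{An instance that has an optimal solution.}
\KwOut{The coordinates $x^*_Q$ of an optimum.}
$L:=\{0\}$\;
\While{true}{
Find $x^0$ attaining $r_1:=\min\{\dist((x,b),L):(x,b)\in K+L\}$.\;
Find $\hat x$ minimizing $f$ over $\{x:(x-x^0,0)\in L\}$.\;
$r_2:=\max\{-\nabla f(\hat x)^Td:(d,0)\in K+L,\ |d_i|\le1/q_i\text{ for }i\in Q\}$\;
$r:=r_1+r_2$\;
\lIf{$r=0$}{\Return $\hat x_Q$}
Solve~\eqref{lp} with $R:=\Gamma\eta r$, and let $\tilde x$ be the $x$-part of its solution.\;
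$L:=\mathrm{Snap}(L,(\tilde x,b))$\;
}
\caption{Relaxation Algorithm}\label{alg:main}
\end{algorithm}

In all three linear programs, the data $b,c,q$ and the numbers derived from them occur only in the objective and on the right-hand side. The condition $z\in K+L$ is written as $z=y+B\lambda$ with $y\in K$, where $B$ is the integer basis of $L$.

\subsection{Analysis}

Consider one iteration in which $L$ is safe. The affine space over which $\hat x$ is chosen consists of feasible points of $P(L)$. Hence the convex quadratic $f$ is bounded below on it, and $\hat x$ exists. Moreover, $\dist((\hat x,b),L)=r_1$. We write $\hat g=\nabla f(\hat x)$ and $D=\{d:(d,0)\in K+L\}$. Since $0\in D$, we have $r_2\ge0$.

\begin{lemma}\label{scale}
The number $r$ is finite, and the following hold.
\begin{enumerate}
\item Every optimum $x^*$ of $P(L)$ satisfies $r\le3N\Gamma\theta\cdot\dist((x^*,b),L)$.
\item Some optimum $x^*$ of $P(L)$ satisfies $\|x^*-\hat x\|_\infty\le\Gamma\eta r$.
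\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $\rho=\dist((x^*,b),L)$ and $g^*=\nabla f(x^*)$. By definition, $r_1\le\rho$. Write $L=\{z:Ez=0\}$, and let
\[
X=\{x:E(x,b)=E(x^0,b)\},\qquad X'=\{x:E(x,b)=E(x^*,b)\}.
\]
The right-hand sides differ by at most $\theta(r_1+\rho)\le2\theta\rho$. All points of $X'$ are feasible for $P(L)$, so $x^*$ minimizes $g^{*T}x$ over $X'$. By Lemma~\ref{prox}, some minimizer of $f$ over $X$ lies within distance $2\Gamma\theta\rho$ of $x^*$. This minimizer agrees with $\hat x$ on $Q$. Hence $|x_i^*-\hat x_i|\le2\Gamma\theta\rho$ for $i\in Q$.

All points of $x^*+D$ are feasible, so $g^{*T}d\ge0$ for $d\in D$. For every $d$ in the linear program that defines $r_2$, we get
\[
-\hat g^Td\le(g^*-\hat g)^Td=\sum_{i\in Q}q_i(x_i^*-\hat x_i)d_i\le2n\Gamma\theta\rho .
\]
Thus $r_2$ is finite, and $r\le\rho+2n\Gamma\theta\rho\le3N\Gamma\theta\rho$.

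\item By duality for the linear program that defines $r_2$, there is a vector $g$ with
\[
g^Td\ge0\ \text{ for all }d\in D,\qquad g_i=\hat g_i\ \text{ for }i\notin Q,\qquad\sum_{i\in Q}\frac{|g_i-\hat g_i|}{q_i}=r_2 .
\]
So $\hat x$ minimizes $g^Tx$ over
\[
X'=\hat x+D=\{x:h^T(x,b)\ge h^T(\hat x,b)\text{ for all }h\in\HH_L\}.
\]
For $h\in\HH_L$, we have $0\le h^T(\hat x,b)\le\eta r_1$, because $h\perp L$. Hence the right-hand sides of $X'$ differ by at most $\eta r_1$ from those of the feasible set $X$ of $P(L)$. Lemma~\ref{prox} with $\delta=\eta r$ gives the claim.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{refine}
If $r>0$, then $\tilde x$ satisfies the hypotheses of Theorem~\ref{snap} with $\eps=2\Gamma^2\eta r/2^k$.
\end{lemma}

\begin{proof}
Let $X$ be the set of feasible points of $P(L)$ with $\|x-\hat x\|_\infty\le R$. By Lemma~\ref{scale}, it contains an optimum of $P(L)$. So every minimizer of $f$ over $X$ is such an optimum.

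Let $\delta=2R/2^k$. Let $\tilde f$ arise from $f$ by interpolating the $i$-th summand linearly on the grid $\hat x_i-R+\delta\ZZ$. With $\tau_i=(x_i-\hat x_i+R)/(2R)$, we have
\[
f(x)=\text{const}+\hat g^Tx-2R^2\sum_iq_i\,\tau_i(1-\tau_i).
\]
By Lemma~\ref{saw}, replacing $\tau_i(1-\tau_i)$ by $\psi_k(\tau_i)$ yields $\tilde f$ on $X$. After scaling the variables of that lemma by $2R$, we see that~\eqref{lp} minimizes $\tilde f$ over $X$.

Hence $\tilde x$ minimizes $g^Tx$ over $X$ for some subgradient $g$ of $\tilde f$ at $\tilde x$. On each cell, the slope of the interpolation equals the derivative at the midpoint of the cell. Therefore $|g_i-\partial_if(\tilde x)|\le q_i\delta$ for all $i$. Lemma~\ref{prox} with $X'=X$ gives an optimum $x^*$ of $P(L)$ with $\|\tilde x-x^*\|_\infty\le\Gamma\delta=\eps$.

By the choice of $k$, we have $r/(3N\Gamma\theta)>3M\eta\eps$. The first part of Lemma~\ref{scale} now yields
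\[
\dist((\tilde x,b),L)\ge\frac r{3N\Gamma\theta}-\eps>2M\eta\eps.\qedhere
\]
\end{proof}

\begin{theorem}\label{rounds}
Algorithm~\ref{alg:main} stops after at most $N+1$ iterations and returns the coordinates on $Q$ of an optimum of the input problem.
\end{theorem}

\begin{proof}
By Lemma~\ref{refine} and Theorem~\ref{snap}, each iteration with $r>0$ keeps $L$ safe and raises its dimension. This can happen at most $N$ times. If $r=0$, then $\hat x$ is optimal for $P(L)$ by the second part of Lemma~\ref{scale}. Since $L$ is safe, $\hat x$ has the correct coordinates on $Q$.
\end{proof}

\section{Initialization}\label{sec:init}

In this section, we explain how the linear programs are solved, and we justify the assumption that an optimum exists.

\subsection{Removing Large Numbers}

If $\HH$ is listed explicitly, then Tardos' algorithm~\cite{Tardos} solves all our linear programs. For the oracle case, we combine the following two results.

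Frank and Tardos~\cite{FT} take a vector $v\in\QQ^\nu$ and an integer $Z\ge1$. With $\poly(\nu,\log Z)$ operations on numbers of polynomial length, they compute $\tilde v\in\ZZ^\nu$ with $\|\tilde v\|_\infty\le2^{4\nu^3}Z^{\nu(\nu+2)}$ such that $v^Ty$ and $\tilde v^Ty$ have the same sign for all $y\in\ZZ^\nu$ with $\|y\|_1<Z$.

Gr\"otschel, Lov\'asz and Schrijver~\cite[Section~6.5]{GLS} solve a linear program in oracle-polynomial time, given a separation oracle whose answers have bounded encoding length. They detect infeasibility and unboundedness. Otherwise, they return a basic optimal dual solution supported on inequalities given by the oracle.

\begin{lemma}\label{lps}
Consider the linear program $\min\{w^T\xi:G\xi\le\beta,\ T\xi\in K\}$, where $G,T$ are integer matrices and $w,\beta$ are rational vectors. It can be solved with a number of operations and oracle calls that is polynomial in $\log\eta$ and the encoding lengths of $G$ and $T$. The query points have encoding length polynomial in the same quantities.
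\end{lemma}

\begin{proof}
Within this proof, a number is \emph{short} if its encoding length is polynomial in these quantities. By splitting variables, we may assume that $\xi\ge0$ is among the constraints. Let $\nu$ be the number of variables. A \emph{basis} is a set of $\nu$ linearly independent constraints.

By Cramer's rule, primal feasibility of a basis is determined by the signs of linear forms in $\beta$ with short integer coefficients. Likewise, dual feasibility is determined by the signs of such forms in $w$. We apply the algorithm of Frank and Tardos to $\beta$ and to $w$, with a short $Z$ that exceeds the $\ell_1$-norms of all these forms. The resulting program with short data $\tilde\beta,\tilde w$ has the same primal feasible bases and the same dual feasible bases. Since the constraint matrix has full column rank, it is also feasible or bounded exactly when the original program is.

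Next, we replace $\tilde w$ by $\tilde w'=\tilde w+(\tau,\tau^2,\dots,\tau^\nu)$ for a sufficiently small short $\tau>0$. Then $\tilde w'$ is not spanned by fewer than $\nu$ constraint normals, and every basis that is dual feasible for $\tilde w'$ is dual feasible for $\tilde w$. A bounded program stays bounded, as $\xi\ge0$, and an unbounded program stays unbounded.

We solve this program by~\cite{GLS}. If it has an optimum, then the dual solution is supported on a full basis, which is primal feasible by complementary slackness. This basis is primal and dual feasible for $\beta$ and $w$ as well. Gaussian elimination yields the corresponding optimal point.
\end{proof}

\subsection{Feasibility and Boundedness}

One linear program decides feasibility. Suppose that the input problem is feasible. A second linear program looks for a direction $d$ with $(d,0)\in K$, $d_Q=0$ and $c^Td\le-1$. If there is one, then $f$ is unbounded below.

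Otherwise, Farkas' lemma gives a vector $g$ with $g_i=c_i$ for $i\notin Q$ and $g^Td\ge0$ whenever $(d,0)\in K$. Then $g^Tx$ is bounded below on the feasible set, and $f(x)-g^Tx$ is bounded below on $\RR^n$. So $f$ is bounded below, and it attains its minimum by the Frank--Wolfe theorem~\cite{FW}.

\section{Networks}\label{sec:net}

We now prove Theorem~\ref{network}. Let $A$ be the node-arc incidence matrix, and consider
\[
\min\{f(x):Ax=b,\ 0\le x\le u\},
\]
where capacities may be infinite. In this section, $x$ has $m$ coordinates. We use two known algorithms, each of which takes $O(m\log m\,(m+n\log n))$ operations. The first is Orlin's algorithm for linear costs~\cite{Orlin}. The second is capacity scaling for integer flows with separable convex costs and with bounds of size $\poly(m)$~\cite{Minoux}, \cite[Section~14.5]{AMO}. We test feasibility with the first. The problem is unbounded exactly if it is feasible and the uncapacitated arcs with $q_e=0$ contain a negative cycle.

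Suppose that $X$ and $X'$ in Lemma~\ref{prox} consist of the flows with $Ax=b$ under different arc bounds. Then $x-x'$ decomposes conformally into at most $m$ cycles with entries in $\{0,\pm1\}$. So the proof of the lemma applies with $m$ in place of $\Gamma$.

Instead of a subspace, we maintain a set $I$ of \emph{retained} bounds. Initially it contains all finite bounds, so $|I|\le2m$. Let $P_I$ be the problem with only these bounds, and let $\sigma(x)$ be the sum of their slacks. The invariant is that $P_I$ has the original optimal value. An iteration has four steps.

\begin{enumerate}
\item Find a feasible flow $x^0$ of $P_I$ that minimizes $\sigma$, and let $r_1=\sigma(x^0)$.
\item Fix every arc that has a retained bound at its value in $x^0$. Minimize $f$ over the other arcs subject to $Ax=b$, and call the result $\hat x$.
\item Let $r_2$ be the maximum of $-\nabla f(\hat x)^Td$ over all circulations $d$ with $|d_e|\le1/q_e$ for $e\in Q$, with $d_e\ge0$ if the lower bound of $e$ is retained, and with $d_e\le0$ if its upper bound is retained. Let $r=r_1+r_2$, and stop if $r=0$.
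\item Let $\delta=r/(10m^4)$. Minimize $f(\hat x+\delta\zeta)$ over all integer circulations $\zeta$ with $\|\zeta\|_\infty\le10m^5$ that respect the retained bounds. Remove from $I$ a bound of largest slack at $\tilde x=\hat x+\delta\zeta$.
\end{enumerate}

\paragraph{Correctness.}
We follow the proof of Lemma~\ref{scale}. Let $x^*$ be any optimum of $P_I$, and let $\rho=\sigma(x^*)\ge r_1$. On each fixed arc, $x^0$ and $x^*$ differ by at most $\rho$, since both have slack between $0$ and $\rho$ in the same bound. Lemma~\ref{prox} gives $|\hat x_e-x_e^*|\le m\rho$ for $e\in Q$. Hence $r_2\le m^2\rho$ and $r\le2m^2\rho$. If $r>0$, then at every optimum some retained bound has slack at least $r/(4m^3)$.

Next, we move every retained bound to the value of its arc in $\hat x$, which changes it by at most $r_1$. With the dual solution of step~3, Lemma~\ref{prox} shows that some optimum lies within distance $mr$ of $\hat x$. In particular, $\hat x$ is optimal if $r=0$.

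The box in step~4 has radius $mr$, so it contains an optimum. The integrality of $\zeta$ amounts to rounding the retained bounds inwards by less than $\delta$. Since $A$ is totally unimodular, $\tilde x$ minimizes the piecewise linear interpolation of $f$ over all real flows in the rounded box. By Lemma~\ref{prox}, it lies within distance $\eps=m\delta=r/(10m^3)$ of an optimum $x^*$ of $P_I$.

Some retained bound has slack at least $2.5\,\eps$ at $x^*$, and thus more than $\eps$ at $\tilde x$. So the bound that we remove has slack more than $\eps$ at $\tilde x$, and positive slack at $x^*$. The invariant is preserved, and there are at most $2m+1$ iterations. At the end, we fix $x_Q=\hat x_Q$ and solve one linear min-cost flow problem with the original bounds.

\paragraph{Running time.}
Steps~1 and~3 are linear min-cost flow problems. Step~4 is an integer convex flow problem, whose bounds are rounded by binary search.

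Step~2 is an electrical flow problem with resistances $q_e\ge0$ on the arcs without retained bounds. This network gains at most one arc per iteration. We ground a root in each of its components. We maintain the matrix $Y$ in which $Y_{vw}$ is the voltage at $v$ when a unit current flows from $w$ to its root. A new arc $e$ with incidence vector $a$ is handled with $O(n^2)$ operations as follows.
\begin{itemize}
\item If $e$ lies inside a component, then $Y$ becomes $Y-Yaa^TY/(q_e+a^TYa)$. It is unchanged if the denominator is zero.
\item If $e$ joins two components, then we move both roots to the endpoints of $e$. Moving a root to $s$ replaces $Y_{vw}$ by $Y_{vw}-Y_{vs}-Y_{sw}+Y_{ss}$ within its component. We then keep one root, and add $q_e$ to all entries within the other component.
\end{itemize}
The entries of $Y$ are quotients of determinants in the input data, so they have polynomial length.

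Every cycle of unfixed arcs with $q_e=0$ has cost zero, because $P_I$ is bounded. Subtracting potential differences from $c$, we may thus assume that $c_e=0$ on these arcs. The remaining linear costs become current sources of size $c_e/q_e$. One multiplication by $Y$ gives the voltages, and hence the flows on the unfixed arcs with $q_e>0$. The flow on the arcs with $q_e=0$ is completed along a spanning forest.

Altogether, an iteration takes $O(m\log m\,(m+n\log n))$ operations. This proves Theorem~\ref{network}.\qed

\section{Summary}

We first test feasibility and boundedness as in Section~\ref{sec:init}. We then run Algorithm~\ref{alg:main}, which returns $x_Q^*$ by Theorem~\ref{rounds}. Finally, we minimize $c^Tx$ subject to $(x,b)\in K$ and $x_Q=x_Q^*$. The result is an optimum of the input problem.

Each of the at most $N+1$ iterations consists of three linear programs, one linear system and one call of Algorithm~\ref{alg:snap}. The constraint matrices of the linear programs have $O(Nk)$ rows and columns, and integer entries of absolute value at most $M$. Since $k=\poly(N,\log\eta)$, Lemma~\ref{lps} and Theorem~\ref{snap} bound the number of operations and oracle calls by $\poly(N,\log\eta)$.

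An iteration has a constant number of steps. Each step keeps the length of its numbers polynomial in that of its own input, where we use~\cite{Edmonds} for Gaussian elimination. Only the basis of $L$ is passed to the next iteration, and its entries are bounded by $M$. Hence all numbers have polynomial length, and Theorem~\ref{main} is proved.

It remains to derive Corollary~\ref{cor}.
\begin{enumerate}
\item Take $K=\{(x,\beta):Ax\le\beta\}$.
\item For a nonempty $0/1$ polytope $X$, take $K=\{(tx,t):x\in X,\ t\ge0\}$ and $b=1$. By the equivalence of optimization and separation~\cite[Chapter~6]{GLS}, this cone has a polynomial-time separation oracle that returns integer inequalities of length $\poly(n)$. It is called only on points of length $\poly(n)$.
\item The arc formulation of multicommodity flow, with an extra variable for the total flow on each arc, has a $\{0,\pm1\}$ constraint matrix. The Wardrop equilibria for latencies $c_e+q_ex_e$ are the minimizers of $\sum_e(c_ex_e+\frac12q_ex_e^2)$ over such flows~\cite{BMW}. So the first part applies.
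\item If $W$ is symmetric and diagonally dominant with nonnegative diagonal, then
\[
x^TWx=\sum_{i<j}|W_{ij}|\big(x_i+\operatorname{sign}(W_{ij})\,x_j\big)^2+\sum_i\Big(W_{ii}-\sum_{j\ne i}|W_{ij}|\Big)x_i^2 .
\]
We introduce a variable for each of the linear forms in the first sum. This makes the objective separable, and it adds only equations with coefficients in $\{0,\pm1\}$.\qed
\end{enumerate}

\end{document}
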